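\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\less}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{On the nonlinear dynamics near the Ellis wormhole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Einstein equations with a ghost scalar field,
\[ {\rm Ric}=-2\,d\phi\otimes d\phi, \]
admit a static traversable wormhole, which is linearly unstable. Shinkai and Hayward found numerically in 2002 that its perturbations either collapse to a black hole or expand without bound. We prove this for all small spherically symmetric perturbations whose unstable component is not quadratically small. We also prove the mass gap and the logarithmic lifetime law which they observed. For reflection symmetric perturbations that fix $\phi$ at infinity we obtain a complete trichotomy: the two outcomes are separated by a Lipschitz hypersurface, on which solutions converge to a static wormhole.
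\end{abstract}

\section{Introduction}

We study the system
\begin{equation}\label{eq:E}
{\rm Ric}({\bf g})=-2\,d\phi\otimes d\phi,\qquad \Box_{\bf g}\phi=0
\end{equation}
in four dimensions and in spherical symmetry. Because of the minus sign, the null energy condition fails. We write
\[ {\bf g}=-4N\,du\,dv+r^2d\sigma_{S^2},\qquad t=u+v,\quad x=v-u,\qquad Z=re^{i\phi}. \]
For each $b>0$ there is the static solution $N=1$, $Z=b+ix$, that is,
\[ {\bf g}=-dt^2+dx^2+(b^2+x^2)\,d\sigma_{S^2},\qquad \phi=\arctan(x/b). \]
It was found by Ellis~\cite{E1} and Bronnikov~\cite{Br}, and since Morris and Thorne~\cite{MT} it has been the standard example of a traversable wormhole. Gonz\'alez, Guzm\'an and Sarbach~\cite{GGS1} reduced its linear perturbations (for $b=1$) to a wave equation with the operator
\[ H=-\partial_x^2-V,\qquad V=3\jb{x}^{-4},\qquad \jb{x}=(1+x^2)^{1/2}. \]
This operator has the odd zero energy resonance $\zeta=x/\jb{x}$ and exactly one negative eigenvalue $-k^2$. Numerically, $k\approx1.182$. Let $g$ be the even positive ground state with $g(0)=1$. Our aim is to find out what this instability leads to.

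We pose smooth data on the null cones $C_+=\{u=0,\ v\ge0\}$ and $C_-=\{v=0,\ u\ge0\}$, which run from a sphere $O$ into the two ends. We use affine parameters, so that $N=1$ on $C_\pm$. The maximal development is denoted by $\cQ\subset[0,\infty)^2$. A sphere is {\em trapped} if $r_u,r_v<0$, and {\em anti-trapped} if $r_u,r_v>0$.

We say that a solution {\em collapses} if there are $u_H,v_H\in(0,\infty)$ such that:
\begin{itemize}
\item $\cQ$ contains the closed strips $\{u\le u_H\}$ and $\{v\le v_H\}$, and $r$ has a positive lower bound there;
\item $r\to\infty$ along every ray $u={\rm const}<u_H$ and every ray $v={\rm const}<v_H$;
\item on ${\mathcal B}=\cQ\cap\{u\ge u_H,\ v\ge v_H\}$ one has $r_u,r_v\le0$, and $\inf r=0$ on some bounded part of $\mathcal B$.
\end{itemize}
Thus $u=u_H$ and $v=v_H$ are the event horizons of the two ends. We shall see that the curvature is then unbounded in $\mathcal B$, and that both null infinities are complete. We say that a solution {\em expands} if $\cQ=[0,\infty)^2$, $N$ is bounded, $r\ge c(1+t)$ everywhere for some $c>0$, and some future inextendible timelike curve consists of anti-trapped spheres.

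To measure the distance to the wormhole, we scale and shift $\phi$ so that $Z(O)=1$. Let $m=\frac r2(1-|\nabla r|^2)$ be the Hawking mass, and let $Y=(f,B_+,B_-)$ be given by
\[ f=(r^3|\nabla\phi|^2-2m)(O),\qquad B_+(s)=\frac{(r^2\phi_v)_v}{r}(0,s),\qquad B_-(s)=-\frac{(r^2\phi_u)_u}{r}(s,0). \]
These quantities vanish for the wormhole. The {\em size} of the data is
\[ \eps=|Z_v(O)-i|+|Z_u(O)+i|+\|Y\|,\qquad \|Y\|=|f|+\sum_\pm\sup_{s\ge0}\,\jb{s}^4|B_\pm(s)|, \]
and their {\em unstable component} is
\[ \ell(Y)=f+\int_0^\infty e^{-ks}g(s)\,(B_++B_-)(s)\,ds . \]
Our first result is the following.

\begin{theorem}\label{thm:one}
There are constants $\eps_0,c_0,C_0>0$ with the following property. Consider data of size $0<\eps\le\eps_0$ with $|\ell(Y)|\ge C_0\eps^2$. If $\ell(Y)>0$, the solution expands. If $\ell(Y)<0$, it collapses. In the latter case $r\ge c_0$ along both event horizons, and
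\begin{equation}\label{eq:life}
u_H,\ v_H=\frac1{2k}\log\frac1{|\ell(Y)|}+O(1).
\end{equation}
\end{theorem}

For example, leave the data on $C_-$ and at $O$ unchanged, and set $r^2\phi_v=1+a\chi(v)$ on $C_+$, with $0\le\chi\in C_c^\infty(0,\infty)$, $\chi\ne0$. Since $e^{-ks}g/\jb{s}$ is decreasing, $\ell(Y)=ca+O(a^2)$ with $c>0$. So an arbitrarily weak pulse produces a black hole if it weakens the ghost field, and expansion if it strengthens it. The radius of the black hole does not tend to zero with $a$.

Next, we describe the threshold. We call the data {\em symmetric} if $Z(s,0)=\overline{Z(0,s)}$ and $\phi\to\pm\pi/2$ along $C_\pm$. Small symmetric data are parametrized by the small smooth triples $Y$ which are {\em even}, meaning that $B_+=B_-$; see Section~\ref{sec:thr}. Let $Y_*$ be the even triple of the growing mode, normalized by $\ell(Y_*)=1$; see~\eqref{eq:Ystar}.

\begin{theorem}\label{thm:two}
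Let $\rho>0$ be small, and let $\Sigma_0$ be the set of smooth even triples $W$ with $\ell(W)=0$ and $\|W\|\le\rho$. There is a function $h:\Sigma_0\to\R$ with
\[ |h(W)|\less\|W\|^2,\qquad |h(W)-h(\tilde W)|\less\rho\,\|W-\tilde W\| \]
such that the solution with symmetric data $W+aY_*$, $|a|\le\rho$, collapses if $a<h(W)$ and expands if $a>h(W)$. If $a=h(W)$, then $\cQ=[0,\infty)^2$ and there are constants $b,\lambda=1+O(\eps)$ with
\begin{equation}\label{eq:conv}
|N-\lambda^2|+|Z_v-i\lambda|+|Z_u+i\lambda|+\frac{|Z-b-i\lambda x|}{\jb{x}}\less\frac{\eps}{\jb{\min(u,v)}^{2}} .
\end{equation}
In other words, the solution converges to the Ellis wormhole of radius $b$.
\end{theorem}

The alternative between collapse and expansion was discovered numerically by Shinkai and Hayward~\cite{SH}. They also observed the mass gap and a logarithmic lifetime law. In their coordinates, \eqref{eq:life} has the slope $1/(\sqrt2k)\approx0.598$, and they measured $0.60$. Further simulations are in \cite{GGS2,DHNS} and, recently, in \cite{Kain,Shi}. To our knowledge, the previous theorems on this instability concern the linearized equations only; see \cite{GGS1,BFZ,CPP,CPS}. One obstacle is that a trapped sphere no longer forces a singularity. Indeed, Penrose's theorem does not apply, and outgoing light rays do leave the trapped region. Proposition~\ref{prop:col} below is a substitute which holds for large data.

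Some questions remain open. We do not prove that the black hole settles down to the Schwarzschild solution, nor that the expansion is exponential in proper time, as the simulations indicate. Outside the symmetric class we do not classify the thin set $|\ell(Y)|<C_0\eps^2$. Other behavior does occur there. Ellis' self-similar solutions~\cite{E2},
\[ N=1,\qquad Z=1+ct+i\sqrt{1+c^2}\,x, \]
have $Y=0$, and for $c<0$ their throat pinches off without a mass gap. Hence the condition on $\phi$ at infinity cannot be dropped from Theorem~\ref{thm:two}.

Several techniques are borrowed. The unstable mode is integrated backward in time, as in the stable manifold construction of Krieger and Schlag~\cite{KS} for the critical wave equation, where a negative eigenvalue and a zero resonance also coexist. Following an ejection lemma by a variational argument of Payne--Sattinger type~\cite{PS} is the strategy of Nakanishi and Schlag~\cite{NS}. Lemma~\ref{lem:bog} is a bound of Bogomolny type~\cite{Bog}; the borderline value $\pi$ also appears in Yazadjiev's static uniqueness theorem~\cite{Yaz}. Lemma~\ref{lem:ext} adapts the extension principles of Dafermos~\cite{Daf} and Kommemi~\cite{Kom}. Our linear estimate rests on the familiar combination of compactness and a Liouville theorem, cf.~\cite{MM}.

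In Section~\ref{sec:lin} we show that $r^3|\nabla\phi|^2-2m$ obeys an exact first order system whose linearization is the wave equation for $H$. Section~\ref{sec:large} gives large data criteria for collapse and for expansion. In Section~\ref{sec:ej} we show that a solution which leaves the wormhole meets one of these criteria, and we prove Theorem~\ref{thm:one}. Theorem~\ref{thm:two} is proved in Section~\ref{sec:thr}, and the linear estimate in Section~\ref{sec:lt}.

\section{The master system and the linearized problem}\label{sec:lin}

The system \eqref{eq:E} consists of the wave equations
\begin{equation}\label{eq:wave}
(rr_u)_v=(rr_v)_u=-N,\qquad (r\phi_v)_u=-r_v\phi_u,\qquad (\log N)_{uv}=2\phi_u\phi_v-2r_{uv}/r
\end{equation}
and the constraints
\begin{equation}\label{eq:ray}
(r_u/N)_u=r\phi_u^2/N,\qquad (r_v/N)_v=r\phi_v^2/N .
\end{equation}
Since $2m=r(1+r_ur_v/N)$, it follows that
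\begin{equation}\label{eq:m}
r_{uv}=-2mN/r^2,\qquad 2m_u=r^2r_v\phi_u^2/N,\qquad 2m_v=r^2r_u\phi_v^2/N .
\end{equation}
The equations are invariant under $(u,v,\phi)\mapsto(v,u,-\phi)$. We use the mirror image of a statement without comment.

Equations \eqref{eq:wave} form a semilinear Goursat problem. By the standard theory, it is locally well-posed in $C^1$, with continuous dependence on compact sets. Smoothness and the constraints propagate, and $\cQ$ is a relatively open past subset of the quadrant which contains $C_\pm$.

\begin{lemma}\label{lem:ext}
If $J=[0,u_0)\times[0,v_0)\subset\cQ$ is bounded and $\inf_Jr>0$, then $\bar J\subset\cQ$.
\end{lemma}
\begin{proof}
Integrating $(r^2)_{uv}=-2N$ shows that $r$ is bounded and that $N\in L^1(J)$. We work on a compact subrectangle, with constants independent of it. By \eqref{eq:wave},
\[ |r_v|\le a(v):=C\Big(1+\int N\,du\Big),\qquad |r_u|\le\bar a(u):=C\Big(1+\int N\,dv\Big), \]
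and $\int a+\int\bar a\le C$. The functions $X=|r\phi_v|/a$ and $\bar X=|r\phi_u|/\bar a$ satisfy
\[ X\le C+C\int_0^u\bar a\bar X\,du',\qquad \bar X\le C+C\int_0^vaX\,dv'. \]
Using the weight $\exp(-L\int_0^u\bar a-L\int_0^va)$ with $L$ large, we see that they are bounded. Hence $\phi_u\phi_v\in L^1$, and $(\log Nr)_{uv}=N/r^2+2\phi_u\phi_v$ bounds $|\log N|$. Then $a$ and $\bar a$ are bounded, and so are all first derivatives of $r,\phi,N$. The local theory extends the solution.
\end{proof}

Define
\[ p=r^2\phi_v=\Im(\bar ZZ_v),\qquad q=-r^2\phi_u=-\Im(\bar ZZ_u), \]
\[ \mu=r^3|\nabla\phi|^2-2m=\frac{pq}{Nr}-2m,\qquad \beta=\frac Nr\Big(\frac pN\Big)_v,\qquad \alpha=\frac Nr\Big(\frac qN\Big)_u . \]
The function $\mu$ and the signs of $p,q,\alpha,\beta$ do not depend on the parametrization of $u$ and $v$. For the wormhole, $p=q=1$ and $\mu=\alpha=\beta=0$.

\begin{lemma}
Every smooth solution satisfies
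\begin{gather}
\mu_u=\frac pN\alpha,\qquad \mu_v=\frac qN\beta,\qquad \beta_u=\frac{3Np}{r^4}\mu,\qquad \alpha_v=\frac{3Nq}{r^4}\mu,\label{eq:master}\\
Z_{uv}=\frac{N\mu}{r^3}Z,\qquad (\log N)_{uv}=-\frac{2N\mu}{r^3},\qquad \Re(Z_u\bar Z_v)=-N\Big(1+\frac\mu r\Big),\label{eq:Z}\\
(Z_v/N)_v=ie^{i\phi}\beta/N,\qquad (Z_u/N)_u=-ie^{i\phi}\alpha/N.\label{eq:Zvv}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:m}, $N\mu/r^3=r_{uv}/r-\phi_u\phi_v$. Now \eqref{eq:Z} and \eqref{eq:Zvv} follow by differentiating $Z=re^{i\phi}$ and using \eqref{eq:wave}, \eqref{eq:ray}. Since $(p/r)_u=r_vq/r^2$, we have $\frac qN(p/r)_u=2m_u$, which gives the equation for $\mu_u$. Finally, $\beta=(r\phi_v)_v+r_v\phi_v-r\phi_vN_v/N$, so that
\[ \beta_u=-\phi_u\,(r_{vv}-r_vN_v/N)+r_{uv}\phi_v-r\phi_v(\log N)_{uv}=3r\phi_v\,N\mu/r^3.\qedhere \]
\end{proof}

We regard \eqref{eq:master} as an evolution equation on the cones through $(u,u)$. For $x\ge0$ put
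\[ f(u)=\mu(u,u),\qquad B_+(u,x)=\beta(u,u+x),\qquad B_-(u,x)=\alpha(u+x,u), \]
and let $Y(u)=(f,B_+,B_-)(u)$. Then $Y(0)$ is the triple from the introduction. We identify a triple with the pair of functions $y_\pm=f+\int_0^xB_\pm\,dz$. By \eqref{eq:master},
\begin{equation}\label{eq:lin}
(\partial_u-\partial_x)B_\pm=Vy_\pm+S_\pm,\qquad f'=B_+(u,0)+B_-(u,0)+S_0,
\end{equation}
where
\begin{equation}\label{eq:S}
\begin{split}
S_+&=\Big(\frac{3Np}{r^4}-V\Big)\mu+V\int_0^x\Big(\frac qN-1\Big)B_+\,dz,\\
S_0&=\Big[\Big(\frac qN-1\Big)B_++\Big(\frac pN-1\Big)B_-\Big]_{x=0},
\end{split}
\end{equation}
and $S_-$ is the mirror image of $S_+$.

Let $\kappa=2k$ and $\psi=e^{-kx}g$. As $V$ is integrable, $g\simeq e^{-kx}$ for $x\ge0$. The equation $Hg=-k^2g$ gives
\begin{equation}\label{eq:psi}
\psi'+\kappa\psi=\int_x^\infty V\psi\,dz,\qquad \int_0^\infty V\psi\,dz=k .
\end{equation}
An integration by parts then shows that $\ell(u):=\ell(Y(u))$ satisfies
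\begin{equation}\label{eq:ell}
\ell'=\kappa\ell+S_0+\int_0^\infty\psi\,(S_++S_-)\,dx .
\end{equation}
Let $Y_*=(c_*,B_*,B_*)$, where $c_*=(k\int_\R g^2)^{-1}$ and
\begin{equation}\label{eq:Ystar}
y_*=c_*e^{kx}g\simeq1,\qquad B_*=y_*'=c_*e^{\kappa x}\int_x^\infty V\psi\,dz\simeq\jb{x}^{-4}.
\end{equation}
Then $\ell(Y_*)=1$, and $e^{\kappa u}Y_*$ solves \eqref{eq:lin} without sources.

We use the two weights
\[ \omega_1(u,x)=e^{\kappa u/4}\jb{x}^{-4},\qquad \omega_2(u,x)=\jb{u+x}^{-4}. \]
The first leaves room for the resonance. The second is reserved for even solutions, where the resonance is absent. We write $|Y|\le\Omega$ if $|f(u)|\le\Omega(u,0)$ and $|B_\pm(u,x)|\le\Omega(u,x)$.

\begin{prop}\label{prop:lin}
Let $\Omega=a\omega_1+b\omega_2$ with $a,b\ge0$, $a+b>0$. Let $Y$ solve \eqref{eq:lin} on $[0,U]$, with arbitrary continuous sources and $\sup_u\|Y(u)\|<\infty$. If $b>0$, assume that $Y$ is even. Suppose that $|Y(0)|\le\Omega(0,\cdot)$ and
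\[ |\ell(u)|+|S_0(u)|\le\Omega(u,0),\qquad \int_0^u|S_\pm(u',x+u-u')|\,du'\le\Omega(u,x). \]
Then $|Y|\le C\Omega$, where $C$ is independent of $a,b,U$.
\end{prop}

The proof is given in Section~\ref{sec:lt}.

\section{Large data: collapse and expansion}\label{sec:large}

There is no smallness assumption in this section. We assume only that the data are {\em asymptotically flat}: along $C_\pm$ we have $r\to\infty$, while $\phi$ and $m$ have finite limits $\phi_\pm$ and $M_\pm$.

\subsection{Collapse}
For $0<z\le1$ define the positive increasing function
\[ d(z)=\max_{0\le\theta\le\pi/4}\big(\theta-\sqrt{1-z}\,\tan\theta\big). \]
If $O$ is trapped, then $r_u<0$ on $C_+$ and $r_v<0$ on $C_-$ by \eqref{eq:wave}. Hence $M_\pm\le m(O)$ by \eqref{eq:m}.

\begin{prop}\label{prop:col}
Suppose that $O$ is trapped, that $M_\pm>0$, and that
\begin{equation}\label{eq:crit}
|\phi_+-\phi_-|>\pi-d_+-d_-,\qquad d_\pm=d\big(M_\pm/m(O)\big).
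\end{equation}
Then the solution collapses. Moreover, $r\ge2M_+$ on $\{u\le u_H\}$ and $r\ge2M_-$ on $\{v\le v_H\}$.
\end{prop}

The proof uses only \eqref{eq:wave}--\eqref{eq:m}, so it is valid if $\phi,N\in C^1$ and $r\in C^2$. It starts from the fact that a positive mass limits the variation of $\phi$ outside an apparent horizon.

\begin{lemma}\label{lem:bog}
Let $\gamma$ be a path made of finitely many null segments. Assume that $r=2m$ at its initial point and $r_ur_v<0$ at all other points. Assume also that along $\gamma$ the radius increases to infinity, while $m$ is nonincreasing with values in $[M,m_0]$, $M>0$. Then
\[ \int_\gamma|d\phi|\le\frac\pi2-d(M/m_0). \]
\end{lemma}
\begin{proof}
Write $2m/r=\sin^2\theta$, so that $\theta$ decreases from $\pi/2$ to $0$. In either null direction \eqref{eq:m} gives $-2\,dm\,dr=r^2\cos^2\theta\,d\phi^2$. Therefore
\[ |d\phi|=\tan\theta\,\Big(\frac{dr}r\cdot\frac{-dm}m\Big)^{1/2}\le\frac{\tan\theta}2\Big(\frac{dr}r-\frac{dm}m\Big)=-d\theta . \]
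We use this up to the point where $\theta$ takes a given value $\theta_1\in(0,\pi/4]$. Let $r_1,m_1$ be the values of $r,m$ there. By Cauchy--Schwarz, the rest of $\gamma$ contributes at most
\[ \frac1{\cos\theta_1}\Big(\int-2\,dm\Big)^{1/2}\Big(\int_{r_1}^\infty\frac{dr}{r^2}\Big)^{1/2}\le\tan\theta_1\sqrt{1-M/m_1}. \]
Now use $m_1\le m_0$ and optimize in $\theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:col}]
We use throughout that $rr_v$ is strictly decreasing in $u$, and that $r_v/N$ is nondecreasing in $v$.

{\em Step 1: There is no point with $r_u\ge0$ and $r_v\ge0$.} First, $m\le m(O)$ on every rectangle $[0,u]\times[0,v]\subset\cQ$ without such points. Indeed, at any point of it other than $O$, either $r_u<0$ and $v>0$, or $r_v<0$ and $u>0$. By \eqref{eq:m} we can then move to the past without decreasing $m$. So a maximum point of $m$ with least $u+v$ must be $O$.

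If the claim fails, choose an offending point $P$ with no other one in its past. It does not lie on $C_\pm$. On the segment $v=v_P$, $u<u_P$, we have $r_v>0$ and hence $r_u<0$. Thus $r_u(P)=0$, and likewise $r_v(P)=0$. Follow this segment from $P$ back to $C_+$, and then follow $C_+$ to infinity. Lemma~\ref{lem:bog} applies to this path and gives
\begin{equation}\label{eq:hor}
|\phi(P)-\phi_+|\le\pi/2-d_+ .
\end{equation}
Together with its mirror image, this contradicts \eqref{eq:crit}.

Consequently $m\le m(O)$ on $\cQ$. Wherever $r_v\ge0$ we have $r_u<0$, and the same path shows that $r\ge2m\ge2M_+$. It also gives \eqref{eq:hor} at every point $P\notin C_+$ with $r_v(P)=0$.

{\em Step 2: The exterior regions.} On $C_+$ the radius is convex and tends to infinity, and $rr_u=rr_u(O)-v$. So $r_u$ is bounded there. By \eqref{eq:ray}, there is $c>0$ with
\begin{equation}\label{eq:red}
N\ge c|r_u|\ \text{ where } r_u<0,\qquad N\ge c|r_v|\ \text{ where } r_v<0 .
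\end{equation}
Let $u_H\in(0,\infty]$ be the supremum of $u$ on $\{r_v>0\}$, and define $v_H$ symmetrically. If $u<u_H$, then $r_v>0$ on $\cQ\cap([0,u]\times[v_1,\infty))$ for some $v_1$. By Lemma~\ref{lem:ext}, $[0,u]\times[0,\infty)\subset\cQ$. For $v\ge v_1$ we have $r_v\ge c(1-2m/r)$ by \eqref{eq:red}, and the right-hand side is positive and increasing in $v$. Hence $r\to\infty$. The minimum of $r(u,\cdot)$ is attained at the zeros of $r_v$, so it is at least $2M_+$. If $u_H<\infty$, Lemma~\ref{lem:ext} shows that $\{u\le u_H\}\subset\cQ$, and $r_v\le0$ for $u\ge u_H$.

{\em Step 3: The trapped region $\cT$ is not contained in $[0,u_H)\times[0,v_H)$.} Suppose that it is. For $u<u_H$ let $v_+(u)$ be the first zero of $r_v(u,\cdot)$. This is a nondecreasing function. The points $(u',v_+(u))$ with $u'$ slightly larger than $u$ are trapped, so $v_+(u)<v_H$. Define $u_-(v)<u_H$ symmetrically, and put
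\begin{align*}
F(u)&=\min_vr^2(u,v)=r^2(u,v_+(u)),& s_+(u)&=-rr_u(u,v_+(u))>0,\\
G(v)&=\min_ur^2(u,v)=r^2(u_-(v),v),& s_-(v)&=-rr_v(u_-(v),v)>0 .
\end{align*}
The functions $F,G$ are locally Lipschitz, with $F'=-2s_+$ and $G'=-2s_-$ at their points of differentiability. So they are strictly decreasing. Since $F(u)\ge G(v_+(u))$ and $G(v)\ge F(u_-(v))$, they have a common infimum $A>0$.

Fix $v_0\in(0,v_H)$. We claim that there is a point $P=(u,v)$ with
\begin{equation}\label{eq:mid}
u>u_-(v_0),\quad v_0<v<v_H,\quad -rr_u(P)\ge\tfrac13s_+(u),\quad -rr_v(P)\ge\tfrac13s_-(v).
\end{equation}
To find it, consider
\[ \Phi(u)=\min_{0\le v<v_H}\big(r^2(u,v)-\tfrac13G(v)\big)-\tfrac13F(u). \]
The minimum is attained in $[0,v_+(u)]$, and $\Phi$ is locally Lipschitz. From $r^2\ge\max(F,G)$, and by testing with $v=v_+(u)$, we get
\[ \tfrac13A<\tfrac13F(u)\le\Phi(u)\le\tfrac23F(u)-\tfrac13A . \]
Thus $\Phi>A/3$, and $\Phi\to A/3$ as $u\to u_H$. So there is $u\in(u_-(v_0),u_H)$ at which $F$ and $\Phi$ are differentiable and $\Phi'<0$. Let $v$ be a minimizer for this $u$. Then $\Phi'(u)=2rr_u(P)+\frac23s_+(u)$, which gives the third inequality in \eqref{eq:mid}. Since $r_u(u,v_0)\ge0>r_u(P)$, we have $v>v_0$. As $v'\uparrow v$, every limit point of $u_-(v')$ is a zero of $r_u(\cdot,v)$, and so $\liminf s_-(v')\ge s_-(v)$. By minimality,
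\[ r^2(u,v')-r^2(u,v)\ge\tfrac23\int_{v'}^vs_- . \]
Letting $v'\uparrow v$ gives the last inequality in \eqref{eq:mid}. In particular $P\in\cT$.

There is $v'\in[v_0,v)$ with $r_u(u,v')=0$. At that point $2m=r=\sqrt{G(v')}$, and from there on $m$ is nonincreasing in $v$. So $2m(P)\le\sqrt{G(v_0)}$. On the segment from $P$ to $P_+=(u,v_+(u))$ we use the affine parameter $s=-rr_u$. By \eqref{eq:mid} it increases by a factor of at most $3$. By \eqref{eq:m}, $2\,dm/ds=-rs\,(d\phi/ds)^2$. Since $r\ge\sqrt A$ and $2m(P_+)\ge\sqrt A$, Cauchy--Schwarz gives
\[ |\phi(P_+)-\phi(P)|^2\le\log3\cdot\frac{\sqrt{G(v_0)}-\sqrt A}{\sqrt A}. \]
The same bound holds with $P_-=(u_-(v),v)$ in place of $P_+$. The right-hand side tends to zero as $v_0\to v_H$. Using \eqref{eq:hor} at $P_+$ and its mirror image at $P_-$, we contradict \eqref{eq:crit}.

{\em Step 4: The singularity.} By Step~3 and symmetry, we may assume that $v_H<\infty$ and that $\cT$ contains a segment $\{u_1\}\times[v_1,v_2]$ with $v_H\le v_1<v_2$. On $\cQ\cap\{u\ge u_1,\ v_1\le v\le v_2\}$ we have $r_u\le0$ and $r_v<0$, hence $r\le2m\le2m(O)$. By \eqref{eq:red}, $(r|r_v|)_u=N\ge c'\,r|r_v|$ there. So $r^2(u,v_1)-r^2(u,v_2)$ grows exponentially as long as $(u,v_2)\in\cQ$. As it is bounded, the ray $v=v_2$ leaves $\cQ$ at a finite $u$. By Step~2, $u_H<\infty$. By Lemma~\ref{lem:ext}, $\inf r=0$ on a bounded part of $\cQ$, and by Step~2 this happens in $\mathcal B$.
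\end{proof}

We can now justify the two remarks made after the definition of collapse. In our notation, formula (25) of \cite{GGS2} for the Kretschmann scalar reads
\[ R_{abcd}R^{abcd}=32m^2r^{-6}+4\mu^2r^{-6}+4|\nabla\phi|^4 . \]
This is at least $8r^{-4}$ in $\mathcal B$, where $2m\ge r$. Moreover, $\int_0^{u_H}N\,du\ge rr_v(0,v)\to\infty$ as $v\to\infty$. This is completeness of null infinity in the sense of Christodoulou~\cite{Chr}.

\subsection{Expansion}
Here we use that \eqref{eq:master} preserves positivity.

\begin{prop}\label{prop:exp}
Suppose that $r_u,r_v\ge0$ and $p,q,\mu>0$ at $O$, that $M_\pm\ge0$, and that $\beta\ge0$ on $C_+$ and $\alpha\ge0$ on $C_-$. Then the solution expands.
\end{prop}
\begin{proof}
Along $C_+$ the mass is first nondecreasing and then nonincreasing, so $m\ge0$ there. Also $p$ is nondecreasing, and so is $\mu$ as long as $q>0$. Since $pq=r(\mu+2m)$, the function $q$ cannot vanish. Thus $p,q,\mu>0$ on $C_\pm$.

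Suppose that $p,q,\mu\ge0$ in the past of a point $P\in\cQ$. Then $\alpha,\beta\ge0$ there by \eqref{eq:master}. So $p/N$ is nondecreasing in $v$, while $q/N$ and $\mu$ are nondecreasing in $u$. Hence $p,q,\mu>0$ at $P$. By continuity they are positive on all of $\cQ$, and \eqref{eq:Z} gives $N\le1$.

After a boost $(u,v)\mapsto(cu,v/c)$ we have $|Z_u(O)|^2=|Z_v(O)|^2=:\Lambda$. By \eqref{eq:Z}, $\Lambda\ge1+\mu(O)/r(O)>1$. On $C_+$, \eqref{eq:ray} and \eqref{eq:Zvv} give $(rr_v)_v=|Z_v|^2$ and $(|Z_v|^2)_v=2p\beta/r\ge0$. With \eqref{eq:wave} and $N\le1$ we obtain
\[ rr_v\ge\Lambda v-u,\qquad rr_u\ge\Lambda u-v,\qquad r^2\ge r(O)^2+(\Lambda-1)(u^2+v^2). \]
By Lemma~\ref{lem:ext}, $\cQ$ is the whole quadrant. The wedge $u/\Lambda<v<\Lambda u$ is anti-trapped.
\end{proof}

\section{Small data: ejection}\label{sec:ej}

We now consider data of small size $\eps>0$, and treat two cases in parallel. In case $j=1$ the data are arbitrary, and we put $\eps_1(u)=\eps e^{\kappa u/4}$. In case $j=2$ they are symmetric, so that $Y(u)$ is even, and we put $\eps_2(u)=\eps$.

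By \eqref{eq:Zvv}, $Z_v(0,s)=i+O(\eps)$, and this function converges at the rate $O(\eps\jb{s}^{-3})$. The argument of its limit is $\phi_+$. Thus $\phi_\pm=\pm\pi/2+O(\eps)$, and for symmetric data the limit is $i\lambda$ with $\lambda$ real. In both cases,
\begin{equation}\label{eq:drift}
\int_0^U|Z_u(s,0)+Z_v(0,s)|\,ds\less\eps_j(U).
\end{equation}
Let $D_U=\{\min(u,v)\le U\}$, and define
\begin{gather*}
n(u)=|f(u)|+\sum_\pm\int_0^\infty\jb{x}|B_\pm(u,x)|\,dx\less\|Y(u)\|,\\
\eta(U)=\eps+\int_0^U|Z_u(s,0)+Z_v(0,s)|\,ds+\sup_{[0,U]}n+\int_0^Un\,du .
\end{gather*}

\begin{lemma}\label{lem:geo}
There is $\eta_*>0$ such that if $D_U\subset\cQ$ and $\eta=\eta(U)\le\eta_*$, then on $D_U$
\begin{gather}
|\log N|+|Z_v-i|+|Z_u+i|+\jb{x}^{-1}|Z-1-ix|\less\eta,\label{eq:geo}\\
|p-1|+\jb{x}^{-1}|q-1|\less\eta,\qquad|\mu|\less n(u)\qquad\text{for }x\ge0.\label{eq:pq}
\end{gather}
If $\eta(U)+\|Y(U)\|$ is sufficiently small, then $D_{U+1}\subset\cQ$, and $\|Y(u)\|\less\|Y(U)\|$ for $U\le u\le U+1$.
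\end{lemma}
\begin{proof}
Assume that the left-hand side of \eqref{eq:geo} is at most $1/10$ on $D_U\cap[0,R]^2$. Then $r\simeq\jb{x}$ and $|p|+|q|\less\jb{x}$ there, so that $|\mu|\less n(\min(u,v))$ by \eqref{eq:master}. Hence the integrals of $|\mu|\jb{x}^{-2}$ over this set, and along any null segment in it, are $O(\eta)$. Integrating \eqref{eq:Z} bounds the first three terms of \eqref{eq:geo}. The fourth is bounded by means of
\begin{equation}\label{eq:diag}
Z(u,u)=1+\int_0^u\big(Z_u(s,0)+Z_v(0,s)\big)\,ds+\iint_{[0,u]^2}Z_{uv}
\end{equation}
and an integration away from the diagonal. Continuity in $R$ proves \eqref{eq:geo}. This gives the bound on $q$, and the bound on $p$ for $x=0$. For $x>0$ integrate $(p/N)_v=r\beta/N$.

The same estimates hold on $D_{U+1}\cap[0,R]^2$, with all norms restricted to that set, as long as it lies in $\cQ$ and the restricted $\eta(U+1)$ is at most $\eta_*$. Integrating \eqref{eq:master} then gives $\|Y(u)\|\le\|Y(U)\|+C\int_U^u\|Y\|$. By Gronwall's lemma, $\|Y(u)\|\less\|Y(U)\|$, and so $\eta(U+1)\less\eta(U)+\|Y(U)\|$. By continuity and Lemma~\ref{lem:ext} we may let $R\to\infty$.
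\end{proof}

\begin{lemma}\label{lem:apriori}
If $D_U\subset\cQ$ and $\eta(U)\le\eta_*$, with $\eta_*$ small enough, then on $[0,U]$
\begin{equation}\label{eq:ap}
|Y|\less\Omega:=\eps\,\omega_j+|\ell(U)|e^{-\kappa U/4}\omega_1 .
\end{equation}
Moreover, for $u\le U$,
\begin{equation}\label{eq:ode}
\eta(u)+\|Y(u)\|\less\eps_j(u)+|\ell(u)|,\qquad |\ell'(u)-\kappa\ell(u)|\less\big(\eps_j(u)+|\ell(u)|\big)^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:S} and Lemma~\ref{lem:geo},
\begin{equation}\label{eq:Sb}
|S_\pm|\less\eta\jb{x}^{-4}\Big(|f|+\int_0^x\jb{z}|B_\pm|\,dz\Big),\qquad |S_0|\less\eta\sum_\pm|B_\pm(u,0)| .
\end{equation}
Let $L$ be the least constant with $|Y|\le L\Omega$. It is finite by \eqref{eq:master} and \eqref{eq:pq}. The weight $\omega_1$ contributes $O(e^{\kappa u/4})$ to the bracket in \eqref{eq:Sb}. The weight $\omega_2$ contributes $O(w)$, where $w(u,x)=\jb{u}^{-4}\min(\jb{u},\jb{x})^2$. Splitting at $u=v/2$, we find
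\begin{equation}\label{eq:w}
\int_0^vw(u,v-u)\jb{v-u}^{-\nu}\,du\less\jb{v}^{-\nu},\qquad\nu=2,3,4 .
\end{equation}
It follows that
\[ \int_0^u|S_\pm(u',x+u-u')|\,du'\less\eta L\,\Omega(u,x),\qquad |S_0|+\int_0^\infty\psi|S_\pm|\,dx\less\eta L\,\Omega(u,0). \]
We integrate \eqref{eq:ell} backward from $U$. Since $\Omega(u',0)\le e^{\kappa(u'-u)/4}\Omega(u,0)$ for $u'\ge u$, this yields
\begin{equation}\label{eq:back}
|\ell(u)-e^{\kappa(u-U)}\ell(U)|\less\eta L\,\Omega(u,0).
\end{equation}
Proposition~\ref{prop:lin} now gives $L\less1+\eta L$, which proves \eqref{eq:ap}. Applying \eqref{eq:ap} and \eqref{eq:drift} with $u$ in place of $U$ gives the first bound in \eqref{eq:ode}. The second follows from the first, \eqref{eq:ell} and \eqref{eq:Sb}.
\end{proof}

We fix a small $\delta>0$, and then take $\eps_0$ small in terms of $\delta$. Let $U_*\le\infty$ be the first time at which $|\ell|=\delta$ or $\eps_j=\delta^2$. If $U\le U_*$, $D_U\subset\cQ$ and $\eta(U)\le\eta_*$, then $\eta(U)+\|Y(U)\|\less\delta$ by \eqref{eq:ode}. By Lemma~\ref{lem:geo}, $D_{U+1}\subset\cQ$ and $\eta(U+1)\le C\delta\le\eta_*$. So, by induction, the solution exists and both lemmas apply for all finite $U\le U_*+1$.

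\begin{prop}\label{prop:ej}
Suppose that $U=U_*<\infty$ and $\ell(U)=\sigma\delta$ with $\sigma=\pm1$. If $\sigma=1$, the solution expands. If $\sigma=-1$, it collapses, $r\gtrsim\delta^2$ on the horizons, and $U<u_H,v_H\le U+C(\delta)$.
\end{prop}
\begin{proof}
We check the hypotheses of Section~\ref{sec:large} on the cones through $O'=(U,U)$. By \eqref{eq:ode}, $|\ell(u)|\less\eps e^{Cu}$ up to time $U$. So $U$ is as large as we wish if $\eps_0$ is small.

{\em The profile.} The difference $Y^\flat=Y-\sigma\delta e^{\kappa(u-U)}Y_*$ solves \eqref{eq:lin} with the same sources as $Y$. We have $\eta\less\delta$ and $\delta e^{-\kappa U}\le\delta^2e^{-\kappa U/4}$. By \eqref{eq:back} and Proposition~\ref{prop:lin},
\[ |Y^\flat|\less\eps\,\omega_j+\delta^2e^{-\kappa U/4}\omega_1 . \]
In particular $\|Y^\flat(U)\|\less\delta^2$, and \eqref{eq:Ystar} shows that
\begin{equation}\label{eq:sign}
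\sigma f(U)>0,\qquad\sigma B_\pm(U,\cdot)>0 .
\end{equation}
Let $\mu^*=e^{\kappa(\min(u,v)-U)}y_*(|x|)$. Since $\mu=y_\pm+O(\eta n)$, we also have
\begin{equation}\label{eq:mu}
|\mu-\sigma\delta\mu^*|+\jb{x}^2\,\big|Z_{uv}-\sigma\delta\mu^*(1+ix)\jb{x}^{-3}\big|\le e(\min(u,v))
\end{equation}
on $D_U$, for a function $e$ with $\sup e+\int_0^Ue\less\delta^2$.

{\em The vertex.} The function $x\mu^*$ is odd under $u\leftrightarrow v$. So \eqref{eq:drift}, \eqref{eq:diag} and \eqref{eq:mu} give $\Im Z(O')=O(\delta^2)$. Also
\[ \Re Z_v(O')=\sigma\delta\int_0^U\mu^*(u,U)\jb{U-u}^{-3}\,du+O(\delta^2). \]
As $rr_v=\Re(\bar ZZ_v)$, we get $\sigma r_v(O')\simeq\delta$, and likewise $\sigma r_u(O')\simeq\delta$. Furthermore $p,q>0$ and $m\le1$ at $O'$.

{\em The masses.} Let $v\ge U+1$ and $u\le U$. Then $r_v\ge1/2$ and $p\simeq1$. Since $q/r=N(\mu+2m)/p$, equation \eqref{eq:m} becomes
\[ m_u=\frac{Nr_v}{2p^2}(\mu+2m)^2\gtrsim(\mu+2m)^2 . \]
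By \eqref{eq:pq} with $U=0$, $m(0,v)\ge-C\eps$. By \eqref{eq:mu}, $|\mu|\ge c\delta$ for $U-1\le u\le U$. So either $m(U,v)\ge c\delta/4$, or $|\mu+2m|\ge c\delta/2$ on that interval. In both cases $m(U,v)\gtrsim\delta^2$. As $m(U,\cdot)$ is eventually nonincreasing, the new cones have masses $M_\pm\gtrsim\delta^2$.

By \eqref{eq:pq}, $|\phi_v|\less\jb{x}^{-2}$ and $|\phi_u|\less\jb{x}^{-1}$ for $x\ge0$. So $\phi$ has the same limits on the new cones as on $C_\pm$, and $\phi_+-\phi_-\ge\pi-C\eps$.

{\em Conclusion.} We pass to affine parameters on the new cones. They are comparable to $u-U$ and $v-U$. If $\sigma=1$, Proposition~\ref{prop:exp} applies by \eqref{eq:sign}. If $\sigma=-1$, Proposition~\ref{prop:col} applies once $C\eps_0<d(c\delta^2)$. Together with \eqref{eq:geo} on $D_U$, this proves everything except the upper bound on $u_H,v_H$.

Suppose that this bound fails along a sequence of data, with $\delta$ fixed. By \eqref{eq:Zvv}, the data on the new cones are locally bounded in $C^2$, so a subsequence converges in $C^1_{\rm loc}$. The above bounds at $O'$, on $m$, and on $\phi$ are uniform. Hence the limit satisfies the hypotheses of Proposition~\ref{prop:col}. Its development contains a point where $r$ is smaller than our uniform lower bound for $2M_\pm$. By continuous dependence, the same is true at this point for late members of the sequence. The point then lies beyond both of their horizons, a contradiction.
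\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Take $j=1$, $\ell_0=\ell(0)$ and $z=e^{-\kappa u}\ell$. By \eqref{eq:ode},
\[ |z'|\less\eps^2e^{-\kappa u/2}+z^2e^{\kappa u}\qquad\text{on }[0,U_*]. \]
As long as $|z-\ell_0|\le|\ell_0|/2$, we have $e^{\kappa u}|\ell_0|\le2\delta$. Hence $|z-\ell_0|\le C(\eps^2+\delta|\ell_0|)\le|\ell_0|/4$ if $C_0$ is large. So this bound holds up to $U_*$. In particular $e^{\kappa U_*}\le\eps^{-2}$ and $\eps_1(U_*)\le\eps^{1/2}<\delta^2$. Therefore $\ell(U_*)=\delta\operatorname{sign}\ell_0$ and $\kappa U_*=\log(\delta/|\ell_0|)+O(1)$. Now apply Proposition~\ref{prop:ej}.
\end{proof}

\section{Small data: the threshold}\label{sec:thr}

We first parametrize the symmetric data. Let $Y=(f,B,B)$ be small. By \eqref{eq:Z} and \eqref{eq:Zvv}, the function $Z(s)=Z(0,s)$ has to solve
\[ Z''=ie^{i\phi}B,\qquad Z(0)=1,\qquad Z'(0)=c+i\sqrt{1+f+c^2} \]
for some small real $c$. Conversely, every such solution satisfies \eqref{eq:ray}. The condition $\phi_+=\pi/2$ reads $c=\int_0^\infty B\sin\phi\,ds$. Since $|Z|\simeq\jb{s}$, the functions $Z'$ and $\phi$ depend on $(c,Y)$ in a Lipschitz manner in the supremum norm. The contraction principle gives a unique small $c$. It is Lipschitz in $Y$, and $\eps\simeq\|Y\|$.

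We now take $j=2$, and call a solution a {\em threshold solution} if $U_*=\infty$.

\begin{lemma}\label{lem:conv}
Threshold solutions satisfy $|Y|\less\eps\,\omega_2$ and \eqref{eq:conv}.
\end{lemma}
\begin{proof}
Let $U\to\infty$ in \eqref{eq:ap}. This gives the first claim, and $\eta(\infty)\less\eps$. By symmetry we may assume that $x\ge0$. Then $|\mu|\less\eps w(u,x)$ by \eqref{eq:master}. Recall that $Z_v(0,v)=i\lambda+O(\eps\jb{v}^{-3})$. By \eqref{eq:Z} and \eqref{eq:w} with $\nu=2$,
\[ Z_v=i\lambda+O(\eps\jb{v}^{-2}). \]
On the diagonal $Z$ is real and $Z_u=\bar Z_v$. It follows that $\Re Z$ is bounded. We can then use \eqref{eq:w} with $\nu=3$ to get $\Re Z_v=O(\eps\jb{v}^{-3})$. Hence $Z(u,u)=b+O(\eps\jb{u}^{-2})$ for some $b=1+O(\eps)$. Integrating $Z_v$ and $Z_{uv}$ in $v$ from the diagonal gives the bounds on $Z$ and $Z_u$.

By \eqref{eq:w}, the integral of $|\mu|r^{-3}$ over the complement of $[0,u]^2$ is $O(\eps\jb{u}^{-2})$. So $N=N_\infty+O(\eps\jb{u}^{-2})$ for some constant $N_\infty$. The last identity in \eqref{eq:Z} shows that $N_\infty=\lambda^2$.
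\end{proof}

\begin{lemma}\label{lem:uniq}
Let $\Delta$ denote the difference between two threshold solutions of size at most $\eps$. Then $|\ell(\Delta Y(0))|\less\eps\|\Delta Y(0)\|$.
\end{lemma}
\begin{proof}
Let $L$ be the least constant with $|\Delta Y|\le L\omega_1$ for all $u\ge0$. It is finite by Lemma~\ref{lem:conv}. Let $n$ be the sum of the functions $n$ of the two solutions, and let $\tilde n\less Le^{\kappa u/4}$ be the corresponding function for $\Delta Y$. Put
\[ \Theta(U)=\sup_{D_U}\big(|\Delta\log N|+|\Delta Z_u|+|\Delta Z_v|+\jb{x}^{-1}|\Delta Z|\big)<\infty . \]
For $x\ge0$ we have $|\Delta q|\less\jb{x}\Theta$, and so \eqref{eq:master} gives $|\Delta\mu|\less\tilde n+\Theta n$. The differences of $Z_{uv}$ and of $(\log N)_{uv}$ are therefore $O((\tilde n+\Theta n)\jb{x}^{-2})$. Integrating as in Lemma~\ref{lem:geo}, we get
\[ \Theta(U)\less(1+U)\|\Delta Y(0)\|+Le^{\kappa U/4}+\eps\,\Theta(U). \]
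Hence $\Theta(u)\less Le^{\kappa u/4}$. Integrating $(p/N)_v=r\beta/N$ gives the same bound for $\Delta p$ when $x\ge0$.

Each term in \eqref{eq:S} is the product of a coefficient error and of $\mu$ or $B_\pm$, and both factors are of order $\eps$. Consequently $|\Delta S_\pm|\less\eps L\omega_1$ and $|\Delta S_0|\less\eps Le^{\kappa u/4}$. As $\ell(\Delta Y)$ is bounded, we may integrate \eqref{eq:ell} from infinity, and obtain
\[ |\ell(\Delta Y(u))|\less\eps Le^{\kappa u/4}. \]
Proposition~\ref{prop:lin} gives $L\less\|\Delta Y(0)\|+\eps L$. Now set $u=0$ in the last display.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix $W\in\Sigma_0$. Let $I_\pm$ be the set of $a\in[-\rho,\rho]$ for which $U_*<\infty$ and $\ell(U_*)=\pm\delta$. Since $\eps\less\rho$, the proof of Theorem~\ref{thm:one} shows that $\pm\rho\in I_\pm$.

These sets are relatively open. Indeed, by \eqref{eq:ode}, $|\ell|$ exceeds $\delta$ immediately after $U_*$. The solution depends continuously on $a$ on compact sets, and the contribution of large $x$ to $\ell$ is uniformly small because $\|Y\|\less\delta$.

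By connectedness, some $a=h(W)$ lies in neither set, and so gives a threshold solution. Lemma~\ref{lem:uniq} shows that it is unique and gives the Lipschitz bound. Comparing with the wormhole itself gives the quadratic bound. Using connectedness again, $[-\rho,h(W))=I_-$ and $(h(W),\rho]=I_+$. Proposition~\ref{prop:ej} and Lemma~\ref{lem:conv} complete the proof.
\end{proof}

\section{Linear theory: weighted bounds}\label{sec:lt}

\subsection{A Liouville theorem}
We first classify the bounded ancient solutions of the homogeneous system which have no incoming radiation and no unstable component.

\begin{lemma}\label{lem:liou}
Let $f,B_\pm$ be bounded and continuous for $u\le0$, $x\ge0$. Assume that $\ell(Y(u))=0$ and
\begin{equation}\label{eq:anc}
B_\pm(u,x)=\int_x^\infty V(z)\,y_\pm(u+x-z,z)\,dz,\qquad f'=B_+(u,0)+B_-(u,0).
\end{equation}
Then $y_\pm=\pm c\,\zeta$ for some constant $c$.
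\end{lemma}
\begin{proof}
From $|y_\pm|\less\jb{x}$ we get $|B_\pm|\less\jb{x}^{-2}$. So $y_\pm$ is bounded and has a uniform limit $F_\pm(u)$ as $x\to\infty$. Writing \eqref{eq:anc} in the variables $u$ and $v=u+x$, we see that $B_\pm\in C^1$, with derivatives $O(\jb{x}^{-4})$.

Suppose first that $F_\pm$ are constant. Since $\zeta'=\int_x^\infty V\zeta$, the bounded function $\xi(x)=\sup_u|y_+(u,x)-F_+\zeta(x)|$ satisfies $\xi(x)\le\int_x^\infty zV\xi\,dz$. It vanishes by Gronwall's lemma. Thus $y_\pm=F_\pm\zeta$ and $f=0$, and the equation for $f'$ gives $F_++F_-=0$. So the conclusion holds in this case.

In general, consider the quadratic form
\[ E(y)=\sum_\pm\int_0^\infty(B_\pm^2-Vy_\pm^2)\,dx, \]
which is bounded along our solution. The functions $A_\pm=\partial_uy_\pm-B_\pm$ satisfy $\partial_xA_\pm=Vy_\pm$, $A_\pm(u,0)=B_\mp(u,0)$ and $A_\pm(u,\infty)=F_\pm'$. Therefore
\[ \frac{dE}{du}=\sum_\pm\int_0^\infty\partial_x(B_\pm^2-A_\pm^2)\,dx=-(F_+')^2-(F_-')^2 . \]
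In particular $F_\pm'\in L^2$. A subsequence of the translates $Y(\cdot-n)$ converges locally uniformly to a solution with constant $F_\pm$. This limit is a multiple of the resonance, for which $E=0$. By dominated convergence and monotonicity, $E\to0$ as $u\to-\infty$.

It remains to show that $E\ge0$ on the kernel of $\ell$, for then $E\equiv0$ and $F_\pm$ are constant. If $f=0$, then
\[ E(y)=\sum_\pm\int_0^\infty\zeta^2\,\big((y_\pm/\zeta)'\big)^2\,dx\ge0 . \]
Regard $\psi$ as the even pair $y_\pm=\psi$. By \eqref{eq:psi}, the bilinear form satisfies $E(y,\psi)=-\kappa\,\ell(y)$. Moreover $\ell(\psi)=1+2\int_0^\infty\psi\psi'=0$. So $\ell(y)=0$ implies $E(y)=E(y-f\psi)\ge0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}
Define
\[ (KY)_\pm(u,x)=\int_0^uV(x')\,y_\pm(u',x')\,du',\qquad x'=x+u-u' . \]
If $|Y|\le\Omega$, then $|y_\pm|\less ae^{\kappa u/4}+b\jb{u}^{-4}\min(\jb{u},\jb{x})$. Splitting the integral at $u'=(u+x)/2$ for the second term, we obtain the following for $R\ge1$:
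\begin{enumerate}
\item[(i)] $|KY|\less\Omega$.
\item[(ii)] The part of the integral where $u'\ge R$ and $x'\ge R$ is $O(R^{-2}\Omega(u,0))$.
\item[(iii)] If $f=0$, and $B_\pm=0$ on $\{u\le R\}\cup\{x\le R\}$, then $|KY|\less R^{-2}\Omega$.
\end{enumerate}
In (iii) we use that the first term in the bound for $y_\pm$ gains a factor $R^{-3}$.

Suppose that the proposition is false. Then there are $U_n,\Omega_n,Y_n$ such that the least constant in $|Y_n|\le L\Omega_n$ is $L=1$, while the hypotheses hold with $o(1)\Omega_n$ in place of $\Omega_n$. Integration along characteristics gives
\begin{equation}\label{eq:duh}
B_{n,\pm}=(KY_n)_\pm+o(1)\,\Omega_n .
\end{equation}
For $u\le R$, the weight $\Omega_n$ is comparable to $(a_n+b_n)\jb{x}^{-4}$, with constants depending on $R$. So Gronwall's lemma shows that
\begin{equation}\label{eq:early}
|Y_n|\le o(1)\,\Omega_n\quad\text{on }\{u\le R\},\text{ for every }R .
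\end{equation}
If the same were true on $\{x\le R\}$ for every $R$, then (i), (iii) and \eqref{eq:duh} would give $1\le o(1)+CR^{-2}$, which is absurd. So, along a subsequence, there are $u_n\le U_n$ and bounded $x_n$ with
\[ |f_n(u_n)|+\sum_\pm|B_{n,\pm}(u_n,x_n)|\ge c\,\Omega_n(u_n,0),\qquad c>0 . \]
By \eqref{eq:early}, $u_n\to\infty$.

Put $\tilde Y_n(u)=Y_n(u_n+u)/\Omega_n(u_n,0)$ for $u\le0$. Its components are bounded by $1+o(1)$, uniformly in $x$ and locally uniformly in $u$. The functions $\tilde f_n$ are uniformly Lipschitz on compact sets. So is the contribution of $x'\le R$ to the rescaled $KY_n$, because $\partial_xy_\pm=B_\pm$. The remaining contribution is $O(R^{-2})+o(1)$ by (i), (ii) and \eqref{eq:early}.

By \eqref{eq:duh} and the Arzel\`a--Ascoli theorem, a subsequence of $\tilde Y_n$ converges locally uniformly to a nonzero bounded solution of \eqref{eq:anc}. It has $\ell=0$ by dominated convergence. By Lemma~\ref{lem:liou}, it is given by $y_\pm=\pm c'\zeta$ with $c'\ne0$.

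We may assume that either all $b_n$ are positive or all vanish. In the first case the limit is even. In the second it is bounded by $\omega_1$, and so tends to zero as $u\to-\infty$. Either way $c'=0$, a contradiction. \qed

\end{document}
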